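\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{Lemma*}{Lemma}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\id}{id}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
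\newcommand{\tM}{\widetilde{M}}

\title{Seifert solids and motion groups of $2$--knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be any smooth $2$--knot in $S^4$, and let $Y$ be any Seifert solid for $K$. We show that diffeomorphisms of the knot exterior which are pseudo-isotopic to the identity carry $Y$ to infinitely many Seifert solids, no two of which are topologically isotopic relative to the boundary, or can be isotoped to have disjoint interiors. We also show that the abelianization of the motion group $\pi_1(\operatorname{Emb}(S^2,S^4),K)$ has infinite rank. This extends theorems of Budney and Gabai from the trivial knot to all $2$--knots. Both results come from a theorem on closed $4$--manifolds that have an infinite cyclic cover with finite-dimensional rational homology. Its proof uses the action of barbell diffeomorphisms on a configuration space of pairs of points in the cover.
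\end{abstract}

\maketitle

\section{Introduction}

For a compact smooth manifold $X$, write $\Diff_\partial(X)$ for the diffeomorphisms of $X$ that are supported away from $\partial X$, and $\Diff_{PI}(X)$ for those among them that are pseudo-isotopic to the identity relative to the boundary. Write $\Homeo_\partial(X)$ for the homeomorphisms that fix $\partial X$ pointwise.

A \emph{$2$--knot} is a smooth embedding $K:S^2\to S^4$. Its exterior $E_K$ has boundary $S^2\times S^1$. A \emph{Seifert solid} for $K$ is a compact, connected, oriented, smooth $3$--manifold $Y$, properly embedded in $E_K$, with $\partial Y=S^2\times\{1\}$. Every $2$--knot has one, and others can be made from it by changing its topology. The interesting uniqueness question is whether two solids that are homotopic, and are related by a diffeomorphism of $E_K$, have to be isotopic. Budney and Gabai \cite{BG19} discovered that the answer is no for $3$--balls bounded by the trivial knot. Our first theorem says that the answer is no for every Seifert solid of every $2$--knot.

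\begin{alphthm}\label{thm_A}
Suppose $K$ is a $2$--knot and $Y$ is a Seifert solid for $K$. Then there exist $f_1,f_2,\dots\in\Diff_{PI}(E_K)$ with the following properties.
\begin{enumerate}
\item Each $f_i$, extended by the identity, is smoothly isotopic to the identity of $S^4$.
\item If $i\neq j$ and $h$ is isotopic to the identity in $\Homeo_\partial(E_K)$, then $hf_i(Y)\neq f_j(Y)$, and the interiors of $hf_i(Y)$ and $f_j(Y)$ intersect.
\end{enumerate}
\end{alphthm}

A classical fibered knot has only one fiber surface up to isotopy. Applying Theorem \ref{thm_A} to a fiber shows that this always fails one dimension higher.

\begin{Corollary}
The exterior of every fibered $2$--knot has infinitely many fibrations over $S^1$, all with the same fiber and monodromy, whose fibers are pairwise not topologically isotopic relative to the boundary.
\end{Corollary}

\begin{remark}
For the trivial knot, non-isotopic spanning $3$--balls are due to Budney--Gabai, in the smooth category \cite{BG19} and in the topological category \cite{BG25}. Watanabe \cite{Wat} gave another proof of the smooth result, and found infinitely many smooth isotopy classes of homotopic embeddings of the Poincar\'e sphere $\Sigma$ in $S^1\times\Sigma$. Lin--Xie--Zhang \cite{LXZ26} found subgroups of infinite rank in the topological mapping class group of $S^1\times N$, for every compact oriented $3$--manifold $N$ with infinite fundamental group. Unknotted surfaces of positive genus bound non-isotopic handlebodies, by Hughes--Kim--Miller \cite{HKM} and Kim--Nahm--Tatsuoka \cite{KNT}. We know of no earlier result of this kind that applies to an arbitrary $2$--knot.
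\end{remark}

The second theorem is about the space $\Emb(S^2,S^4)$ of all $2$--knots. Its fundamental group at $K$ is the \emph{motion group} of $K$. For classical knots, the work of Hatcher and Budney (see \cite{Bud}) describes every component of the space of knots, and all the motion groups are finitely generated. Budney and Gabai \cite{BG19} showed that the motion group of the trivial $2$--knot is not. We show that no $2$--knot has a finitely generated motion group.

\begin{alphthm}\label{thm_B}
For every $2$--knot $K$, the abelianization of $\pi_1(\Emb(S^2,S^4),K)$ has infinite rank. The same holds for the motion group of every surface link in $S^4$ that has a spherical component, and for the fundamental group of every component of the space of slice disks in $D^4$ with a fixed boundary.
\end{alphthm}

Both theorems follow from a result on closed $4$--manifolds, stated as Theorem \ref{thm_C} in Part \ref{part_closed}. It also gives the following.

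\begin{Corollary}\label{cor_closed}
Suppose $M$ is a closed, oriented, smooth $4$--manifold with the rational homology of $S^1\times S^3$. Then each of $\pi_0\Diff(M)$ and $\pi_0\Homeo(M)$ has a subgroup of index at most $4$ whose abelianization has infinite rank. In particular, neither group is finitely generated.
\end{Corollary}

Here is an outline of the argument. We start from the method of Lin--Xie--Zhang \cite{LXZ26}, which builds on \cite{BG25}. They implant barbell diffeomorphisms near a circle and detect them by linking numbers in a configuration space of an abelian cover. In that space a point is only kept away from the \emph{nontrivial} translates of the other points. No compactification of the diagonal is involved, so homeomorphisms act on everything. The linking numbers are evaluated on the family of vertical arcs in $I\times N$.

A knot exterior has no such family of arcs, and our task is to find a substitute. Surgery on $K$ gives a closed manifold $M$ whose infinite cyclic cover $\tM$ has finite-dimensional homology. In the space $W=(\tM\times\tM)/\bZ$ of pairs of points, some linear combination of the translates of the diagonal therefore bounds a compact $5$--chain. This chain plays the role of the arcs. In Part \ref{part_conf} we take three distant translates of it and form their triple intersection in the mapping torus of a homeomorphism. The result is a sequence of homomorphisms $\Theta_l$. We show that $\Theta_l$ vanishes on every homeomorphism that preserves a given hypersurface, as soon as $l$ exceeds a bound which \emph{depends only on the hypersurface}. In Part \ref{part_closed} we construct products of barbell diffeomorphisms on which $\Theta_l$ is non-zero, for arbitrarily large $l$.

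Several ingredients have well-known sources. Equivariant triple intersections in configuration spaces were introduced for $3$--manifolds by March\'e and Lescop (see \cite{Les}), and for smooth $4$--manifold bundles by Watanabe \cite{Wat}. Our diffeomorphisms are a version of Watanabe's $\Theta$--graph surgeries, and their evaluation follows the cut-and-paste strategy of Kuperberg--Thurston \cite{KT}. Extracting a homomorphism from cup products in a mapping torus is an idea of Johnson \cite{Joh}. The vanishing result is analogous to Ohtsuki's genus bound for the $2$--loop polynomial \cite{Oht}.

\part{Pairs of points in an infinite cyclic cover}\label{part_conf}

Let $M$ be a closed, connected, oriented, smooth $4$--manifold, and let $\phi\in H^1(M;\bZ)$ be primitive. Let $\tM$ be the corresponding infinite cyclic cover, with deck transformation $t$. We call $\phi$ \emph{acyclic} if $H_*(\tM;\bQ)$ is finite-dimensional. Let $\Homeo(M,\phi)$ be the group of orientation-preserving homeomorphisms $f$ with $f^*\phi=\phi$. Homology and cohomology have real coefficients unless other coefficients are shown.

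\section{The configuration space}

\subsection{Acyclic classes}
The following observation is standard.

\begin{Lemma}\label{lem_acyclic}
If $M$ has the rational homology of $S^1\times S^3$, then a generator of $H^1(M;\bZ)$ is acyclic.
\end{Lemma}

\begin{proof}
Each $H_j(\tM;\bQ)$ is a finitely generated $\bQ[t^{\pm1}]$--module, and we must show that its rank $\rho_j$ is zero. By the Wang sequence, $H_j(\tM;\bQ)/(t-1)$ injects into $H_j(M;\bQ)$, so $\rho_2=0$. Since $\tM$ is connected and non-compact, $\rho_0=\rho_4=0$. The alternating sum of the $\rho_j$ is the Euler characteristic of $M$, which is zero. Hence $\rho_1+\rho_3=0$.
\end{proof}

For the rest of Part \ref{part_conf}, assume that $\phi$ is acyclic.

\subsection{Cohomology with supports}\label{subsec_supports}
Let $Z$ be an oriented topological manifold and let $P\subset Z$ be compact. Define $\cH^*(Z,P)$ to be the cohomology of $Z\setminus P$ with supports in those closed sets that have compact closure in $Z$. If $Z$ has no boundary and $P$ is a polyhedron, then duality gives
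\begin{equation}\label{eq_duality}
\cH^j(Z,P)\cong H_{\dim Z-j}(Z,P).
\end{equation}
Extension by zero from an open neighborhood of $P$ corresponds under \eqref{eq_duality} to the map induced by inclusion.

Now let $P_1,P_2,P_3\subset Z$ be disjoint compact sets, which we call \emph{poles}. Put $Z^\circ=Z\setminus(P_1\cup P_2\cup P_3)$. A closed subset of $Z^\circ$ has \emph{type $i$} if its closure in $Z$ is compact and is disjoint from $P_j$ for both $j\neq i$. Let $\cH_i^*(Z)$ be the cohomology of $Z^\circ$ with supports of type $i$. It is a relative version of $\cH^*(Z,P_i)$, and there is an exact sequence
\begin{equation}\label{eq_relative}
\bigoplus_{j\neq i}H^{*-1}(P_j)\to\cH_i^*(Z)\to\cH^*(Z,P_i).
\end{equation}
All these groups are topological invariants. They are computed by Alexander--Spanier cochains with the stated supports, and by differential forms when $Z$ is smooth; see \cite{Bre}.

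Two sets of different types have compact intersection. So for $u_i\in\cH_i^*(Z)$, the product of any two of $u_1,u_2,u_3$ lies in $H_c^*(Z^\circ)$. If $Z$ has no boundary and the three degrees add up to $\dim Z$, we get a number $\int_Z u_1u_2u_3$.

\begin{Lemma}\label{lem_absolute}
The number $\int_Z u_1u_2u_3$ depends only on the images of the $u_i$ in $\cH^*(Z,P_i)$.
\end{Lemma}

\begin{proof}
It is the pairing of $u_2u_3\in H_c^*(Z^\circ)$ with the image of $u_1$ in $H^*(Z^\circ)$. The same applies to $u_2$ and $u_3$.
\end{proof}

\subsection{An invariant class}
Define
\[
W=(\tM\times\tM)/\langle t\times t\rangle,\qquad T[x,y]=[x,ty],\qquad \Delta_r=\{[x,t^rx]:x\in\tM\}.
\]
Then $W$ is an oriented $8$--manifold. It is an infinite cyclic cover of $M\times M$ with deck transformation $T$. The \emph{diagonals} $\Delta_r=T^r\Delta_0$ are disjoint oriented copies of $M$.

Let $f\in\Homeo(M,\phi)$. Any lift $\tilde f$ commutes with $t$, so $\tilde f\times\tilde f$ induces a homeomorphism $F$ of $W$. It does not depend on the lift, it commutes with $T$, and it preserves $W$ and each $\Delta_r$ with their orientations. The assignment $f\mapsto F$ is a continuous homomorphism.

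By the K\"unneth theorem and the Wang sequence, $H_*(W)$ is finite-dimensional. Fix a polynomial $p$ such that $p(T)$ annihilates $H_*(W)$. Since $T$ is invertible, we may assume $p(0)\neq0$. Write
\[
p(T)^2=\sum_{s=0}^m\lambda_sT^s\quad(\lambda_0\lambda_m\neq0),\qquad P=\Delta_0\cup\dots\cup\Delta_m.
\]
Choose a compact $5$--chain $\Pi_0$ with $\partial\Pi_0=p(T)\Delta_0$, and let $\Pi=p(T)\Pi_0$. Then
\begin{equation}\label{eq_boundary}
\partial\Pi=\sum_s\lambda_s\Delta_s.
\end{equation}

\begin{Lemma}\label{lem_invariant}
The class $[\Pi]\in H_5(W,P)$ is fixed by $F$ for every $f\in\Homeo(M,\phi)$.
\end{Lemma}

\begin{proof}
Let $P'=\Delta_0\cup\dots\cup\Delta_{\deg p}$. The classes $F_*[\Pi_0]$ and $[\Pi_0]$ in $H_5(W,P')$ have the same boundary in $H_4(P')$. Their difference therefore comes from $H_5(W)$, and so it is killed by $p(T)$.
\end{proof}

Fix a relatively compact open set $O\subset W$ that contains $P$ and $\Pi$. Let $\omega\in\cH^3(O,P)$ be the class dual to $\Pi$. We use the same letter for its extensions by zero.

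\section{The homomorphisms $\Theta_l$}

\subsection{Definition of $\Theta_l$}
Fix an integer $l_0>3m$ such that $O\cap T^rO=\emptyset$ whenever $|r|\geq l_0$. For $l\geq l_0$, set
\begin{equation}\label{eq_labels}
(r_1,r_2,r_3)=(0,\ l,\ 3l-m),\qquad P_i=T^{r_i}P.
\end{equation}
The $r_i$ differ from each other by at least $l$, so the sets $T^{r_i}O$ are disjoint. Translating $\omega$ by $T^{r_i}$ therefore defines a class $\omega_i\in\cH_i^3(W)$, and
\begin{equation}\label{eq_products}
\omega_i\omega_j=0\in H_c^6(W^\circ)\qquad\text{for }i\neq j.
\end{equation}

Let $G_l\subset\Homeo(M,\phi)$ be the subgroup of all $f$ such that $F^*\omega_i=\omega_i$ for $i=1,2,3$. It is a union of path components. For $f\in\Homeo(M,\phi)$, let
\[
Z_f=[0,1]\times W\,/\,(1,w)\sim(0,Fw).
\]
This is an oriented $9$--manifold, and we take the mapping tori of the $P_i$ as its poles. The Wang sequence reads
\[
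\cH_i^2(W)\xrightarrow{\ \iota_!\ }\cH_i^3(Z_f)\longrightarrow\cH_i^3(W)\xrightarrow{F^*-1}\cH_i^3(W),
\]
where $\iota_!$ is the push-forward from a fiber.

\begin{Definition}
For $f\in G_l$, choose classes $u_i\in\cH_i^3(Z_f)$ that restrict to $\omega_i$ on the fiber, and define
\[
\Theta_l(f)=\int_{Z_f}u_1u_2u_3.
\]
\end{Definition}

\begin{Proposition}\label{prop_hom}
The number $\Theta_l(f)$ does not depend on the choice of the $u_i$, and $\Theta_l$ is a homomorphism from $\pi_0G_l$ to $\bR$. If $b_2(M)=0$, then $G_l=\Homeo(M,\phi)$.
\end{Proposition}

\begin{proof}
Replacing $u_1$ by $u_1+\iota_!\kappa$ changes the integral by $\pm\int_W\kappa\,\omega_2\omega_3$, which vanishes by \eqref{eq_products}. The same applies to $u_2$ and $u_3$. An isotopy from $f$ to $f'$ gives a homeomorphism $Z_f\cong Z_{f'}$ that preserves the poles and is the identity on one fiber. So $\Theta_l$ is an isotopy invariant.

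Given $f,g\in G_l$, let $\widehat Z$ be the $W$--bundle over a pair of pants whose boundary is $Z_f\sqcup Z_g\sqcup-Z_{fg}$. The base is homotopy equivalent to a wedge of two circles, and $\omega_i$ is fixed by both monodromies. By the Mayer--Vietoris sequence, $\omega_i$ extends to a class $\hat u_i\in\cH_i^3(\widehat Z)$. The class $\hat u_1\hat u_2\hat u_3\in H^9_c(\widehat Z^\circ)$ integrates to zero over the boundary. Hence $\Theta_l(fg)=\Theta_l(f)+\Theta_l(g)$.

If $b_2(M)=0$, then $H^2(P_j)=0$, so $\cH^3_i(W)$ injects into $\cH^3(W,P_i)$ by \eqref{eq_relative}. The image of $\omega_i$ is $F$--invariant by Lemma \ref{lem_invariant}. So every $f$ lies in $G_l$.
\end{proof}

\subsection{A vanishing result}
The point of the next proposition is that the bound is uniform in $f$.

\begin{Proposition}\label{prop_vanishing}
For every compact set $C\subset W$ there is an integer $l_C\geq l_0$ with the following property. If $f\in\Homeo(M,\phi)$ satisfies $F^{-1}(O)\subset C$, then $f\in G_l$ and $\Theta_l(f)=0$ for all $l\geq l_C$.
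\end{Proposition}

\begin{proof}
Choose a compact codimension-zero submanifold $C_1\subset W$ whose interior contains $C\cup O$. The kernel of $H_5(C_1,P)\to H_5(W,P)$ is finite-dimensional. So there is a relatively compact open set $O_1\supset C_1$ such that this kernel maps to zero in $H_5(O_1,P)$. Choose $l_C\geq l_0$ such that $O_1\cap T^rO_1=\emptyset$ whenever $|r|\geq l_C$. These choices do not involve $f$.

Suppose $F^{-1}(O)\subset C$, and let $z$ be a cocycle supported in $O$ that represents $\omega$. Then $F^*z-z$ is supported in the interior of $C_1$, and its class in $\cH^3(W,P)$ is zero by Lemma \ref{lem_invariant}. By \eqref{eq_duality}, it is the coboundary of a cochain supported in $O_1$. Hence there is a cocycle on $[0,1]\times(W\setminus P)$, supported in $[0,1]\times O_1$, which equals $z$ near one end and $F^*z$ near the other. It descends to $Z_f$.

Let $l\geq l_C$. The translates of this cocycle by $T^{r_1},T^{r_2},T^{r_3}$ have disjoint supports in every fiber. They therefore represent classes $u_i\in\cH^3_i(Z_f)$ that restrict to $\omega_i$, and $u_1u_2=0$.
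\end{proof}

A \emph{cross-section} is a closed, connected, smooth hypersurface $Y\subset M$ that is Poincar\'e dual to $\phi$. Its preimage in $\tM$ is a disjoint union of copies $Y_j=t^jY_0$. Let $M_j$ be the compact connected region between $Y_j$ and $Y_{j+1}$. For $g\in\Homeo(M,\phi)$, let $d(Y,gY)$ be the least $w\geq1$ such that some lift of $g$ maps $Y_0$ into $M_0\cup\dots\cup M_{w-1}$. This is a version of Kakimizu's distance \cite{Kak}. It equals $1$ if $gY$ is equal to $Y$ or disjoint from $Y$.

\begin{Corollary}\label{cor_vanishing}
For every cross-section $Y$ and every $w\geq1$ there is an integer $l(Y,w)\geq l_0$ with the following property. If $g\in\Homeo(M,\phi)$ satisfies $d(Y,gY)\leq w$, then $g\in G_l$ and $\Theta_l(g)=0$ for all $l\geq l(Y,w)$.
\end{Corollary}

\begin{proof}
Choose a lift $\tilde g$ that maps $Y_0$ into $M_0\cup\dots\cup M_{w-1}$. Then $\tilde g$ maps $Y_0\cup Y_1$ into $M_0\cup\dots\cup M_w$. The complement of the latter set has two components. Each has non-compact closure and misses the frontier of the compact set $\tilde g(M_0)$, so each is disjoint from $\tilde g(M_0)$. It follows that $\tilde g(M_j)\subset M_j\cup\dots\cup M_{j+w}$ for all $j$.

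Let $C_n\subset W$ be the image of $\bigcup_{|j|\leq n}M_0\times M_j$. These compact sets exhaust $W$, and $\tilde g\times\tilde g$ maps $C_n$ into $C_{n+w}$. Choose $n$ with $O\subset C_n$, and apply Proposition \ref{prop_vanishing} to $f=g^{-1}$ and $C=C_{n+w}$.
\end{proof}

\part{The case of closed $4$--manifolds}\label{part_closed}

In this part $U$ denotes $S^1\times D^3$. The group $\pi_0\Diff_\partial(U)$ is abelian, since two diffeomorphisms can be isotoped to have disjoint supports. When $U$ is embedded in a $4$--manifold, we extend elements of $\Diff_\partial(U)$ by the identity without changing their names.

\begin{alphthm}\label{thm_C}
Suppose $M$ is a closed, connected, oriented, smooth $4$--manifold, and $\phi\in H^1(M;\bZ)$ is primitive and acyclic. Let $U\subset M$ be a tubular neighborhood of a circle on which $\phi$ takes the value $1$. Then there exist $f_1,f_2,\dots\in\Diff_{PI}(U)$ with the following properties, where $A_N\subset\pi_0\Diff_\partial(U)$ is the subgroup generated by the $f_i$ with $i\geq N$.
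\begin{enumerate}
\item The $f_i$ are linearly independent in $\pi_0\Homeo(M,\phi)$, and every finitely generated subgroup of this group contains only finitely many of them.
\item For every cross-section $Y$ and every $w\geq1$ there is an $N$ such that $d(Y,gY)>w$ whenever $g\in\Homeo(M,\phi)$ is isotopic to a nontrivial element of $A_N$.
\item If $b_2(M)=0$, then the $f_i$ are linearly independent in the abelianization of $\pi_0\Homeo(M,\phi)$.
\end{enumerate}
Moreover, given an embedding of $U$ in the interior of a compact simply connected $4$--manifold $X$, the $f_i$ can be chosen to be isotopic to the identity in $\Diff_\partial(X)$.
\end{alphthm}

If $M$ is a rational homology $S^1\times S^3$, then $\Homeo(M,\phi)$ has index at most $4$ in $\Homeo(M)$. So Corollary \ref{cor_closed} follows from Lemma \ref{lem_acyclic} and Statement (3).

For a $2$--knot $K$, let $M_K=E_K\cup(D^3\times S^1)$. This manifold has the homology of $S^1\times S^3$, so a generator $\phi$ of $H^1(M_K;\bZ)$ is acyclic. Extension by the identity maps $\Homeo_\partial(E_K)$ to $\Homeo(M_K,\phi)$. In the next two proofs, $U\subset E_K$ is a thin neighborhood of a meridian, and the $f_i$ are given by Theorem \ref{thm_C} with $M=M_K$ and $X=S^4$.

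\begin{Lemma*}
Theorem \ref{thm_C} implies Theorem \ref{thm_A}.
\end{Lemma*}

\begin{proof}
The hypersurface $\hat Y=Y\cup(D^3\times\{1\})$ is a cross-section of $M_K$. Let $N$ be given by Statement (2) for $\hat Y$ and $w=1$. We show that $f_N,f_{N+1},\dots$ have the required properties. Only Property (2) of Theorem \ref{thm_A} needs proof.

Let $i,j\geq N$ be distinct, and let $h$ be isotopic to the identity in $\Homeo_\partial(E_K)$. Put $g=f_j^{-1}hf_i$. If the property fails, then either $g(Y)=Y$, or the interior of $g(Y)$ is disjoint from $\hat Y$. In the second case, a lift of this interior lies in a single region $M_n$. So does its boundary sphere, and so does the lift of $D^3\times\{1\}$ attached to that sphere. In both cases $d(\hat Y,g\hat Y)=1$. But $g$ is isotopic to $f_j^{-1}f_i$, which is a nontrivial element of $A_N$. This is a contradiction.
\end{proof}

\begin{Lemma*}
Theorem \ref{thm_C} implies Theorem \ref{thm_B}.
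\end{Lemma*}

\begin{proof}
Let $\Diff(S^4,K)$ be the group of orientation-preserving diffeomorphisms that fix $K$ pointwise. By the uniqueness of tubular neighborhoods, there is a homotopy fiber sequence
\[
\Diff_\partial(E_K)\to\Diff(S^4,K)\to\Map(S^2,\SO(2))\simeq\SO(2).
\]
So $\pi_0\Diff(S^4,K)$ is the quotient of $\pi_0\Diff_\partial(E_K)$ by the twist that rotates the $S^1$ factor once across a collar of $S^2\times S^1$. This twist is isotopic to the identity in $M_K$, because the rotation extends over $D^3\times S^1$. We obtain homomorphisms
\begin{equation}\label{eq_motion}
\pi_1(\Emb(S^2,S^4),K)\to\pi_0\Diff(S^4,K)\to\pi_0\Homeo(M_K,\phi),
\end{equation}
the first of which is given by isotopy extension. An isotopy from $\id$ to $f_i$ in $\Diff(S^4)$ moves $K$ around a loop, and \eqref{eq_motion} takes this loop to $f_i$. By Statement (3), these loops are linearly independent in the abelianization.

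If $K$ is a component of a surface link, choose $U$ disjoint from the other components. The same isotopies then give loops of links, which are detected by forgetting the other components. If $D\subset D^4$ is a slice disk, let $K\subset S^4$ be its double. Choose $U\subset D^4$ and take $X=D^4$. The isotopies then give loops of slice disks, which are detected by gluing on the fixed mirror image of $D$.
\end{proof}

It remains to prove Theorem \ref{thm_C}.

\section{Diffeomorphisms on $S^1\times D^3$}

\subsection{A product of two barbell diffeomorphisms}
The \emph{barbell} is the boundary connected sum $\cB=(S^2\times D^2)\natural(S^2\times D^2)$. The cores of the two summands are its \emph{cuffs}, and the $3$--ball $D$ along which the sum is taken is its \emph{mid-ball}. We use the following properties of the barbell diffeomorphism.

\begin{Theorem}[{Budney--Gabai \cite[Propositions 2.6--2.8]{BG25}}]\label{thm_BG}
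There exists $\psi\in\Diff_\partial(\cB)$ with the following properties.
\begin{enumerate}
\item The map $D/\partial D\to\cB/D\simeq S^2\vee S^2$ induced by $\psi|_D$ is, up to sign, the Whitehead product of the two inclusions.
\item If $\cB$ is embedded in a $4$--manifold $X$ so that one cuff bounds a smoothly embedded $3$--ball in $X$, then the extension of $\psi$ lies in $\Diff_{PI}(X)$.
\end{enumerate}
\end{Theorem}

Let
\[
V=(S^2\times D^2)\,\natural\,(S^1\times D^3)\,\natural\,(S^2\times D^2).
\]
Let $S_1,S_2$ be the cores of the two outer summands, and let $S_3$ be the core circle of the middle one. Choose two parallel balls $D_\pm=\{\theta_\pm\}\times D^3$ in the middle summand, so that the outer summands are attached to different components of the complement of $D_+\cup D_-$. Removing an open neighborhood of $D_\mp$ from $V$ leaves a barbell $\cB_\pm$ with cuffs $S_1,S_2$ and mid-ball $D_\pm$. Identify both barbells with $\cB$ by orientation-preserving diffeomorphisms that agree on the outer summands. Let $\psi_\pm\in\Diff_\partial(V)$ be the resulting extensions of $\psi$, and define
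\[
\beta=\psi_+\circ\psi_-^{-1}.
\]

Choose closed forms $\eta_0,\dots,\eta_3$ representing a basis of $H^*(V)$, as follows. Let $\eta_0=1$. Take a map $V\to S_1\vee S_2$ that collapses the middle summand and projects the outer summands to their cores. Let $\eta_1,\eta_2$ be the pull-backs of $2$--forms of integral $1$ on $S_1,S_2$ that vanish near the wedge point. Then $\eta_1\eta_2=0$, and both forms vanish on $D_+$. Let $\eta_3$ be a $1$--form dual to $D_+$, with integral $1$ over $S_3$.

\begin{Lemma}\label{lem_mu}
There are forms $\mu_a$, supported in the interior of $V$, such that $\mu_0=0$ and $\beta^*\eta_a-\eta_a=d\mu_a$.
\end{Lemma}

\begin{proof}
For $a=3$ this holds because $H^1(V,\partial V)\cong H_3(V)=0$. Let $a=1$ or $2$. The class of $\psi_\pm^*\eta_a-\eta_a$ in $H^2(V,\partial V)\cong H_2(V)$ is pushed forward from $H^2(\cB,\partial\cB)\cong H_2(\cB)$, where it depends only on the class of $\eta_a$ in $H^2(\cB)$. The two embeddings $\cB\to V$ induce the same map on $H_2$, and hence on $H^2$. So $\psi_+^*\eta_a-\psi_-^*\eta_a$ has a primitive supported in the interior. Pull this primitive back by $\psi_-^{-1}$.
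\end{proof}

Fix a smooth function $\chi:I=[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$. Define closed forms on $I\times V$ by
\[
\tilde\eta_a=\eta_a+d(\chi\mu_a).
\]

\begin{Lemma}\label{lem_cubic}
We have $\int_{I\times V}\tilde\eta_1\tilde\eta_2\tilde\eta_3=\pm1$.
\end{Lemma}

\begin{proof}
Since $\eta_1\eta_2=0$, the closed form $\tilde\eta_1\tilde\eta_2$ vanishes near the boundary of $I\times V$. By Stokes' theorem we may replace $\tilde\eta_3$ with $\eta_3$, so the integral equals $\pm\int_{I\times D_+}\tilde\eta_1\tilde\eta_2$. On $I\times D_+$ we have $\tilde\eta_a=d(\chi\mu_a)$ for $a=1,2$, and therefore
\[
\int_{I\times D_+}\tilde\eta_1\tilde\eta_2=\frac12\int_{D_+}(\mu_1\,d\mu_2+d\mu_1\,\mu_2)=\int_{D_+}\mu_1\,d\mu_2.
\]
The map $\psi_-$ is the identity on $D_+$, so $d\mu_a=\psi_+^*\eta_a$ there. The last integral is thus Whitehead's formula for the Hopf invariant of the map $S^3\to S^2\vee S^2$ in Theorem \ref{thm_BG} (1). It equals $\pm1$.
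\end{proof}

\subsection{Embeddings of $V$}\label{subsec_embeddings}
Fix a $4$--ball $B$ in the interior of $U$. We choose a Borromean link $L=L_1\sqcup L_2\sqcup L_3$ in the interior of $B$. Its components $L_1$ and $L_2$ are $2$--spheres that bound disjoint $3$--balls. The circle $L_3$ is the boundary of an embedded punctured torus $\Sigma\subset B\setminus(L_1\cup L_2)$ whose two standard curves are meridians of $L_1$ and $L_2$. In particular, $L_3$ has linking number zero with $L_1$ and with $L_2$.

For $k\geq0$, join $L_1$ and $L_2$ to $L_3$ by disjoint arcs that wind around $U$ a total of $3k$ and $2k$ times respectively. We require each arc to meet $B$ in two end segments that do not depend on $k$. Thickening $L$ and the arcs gives an orientation-preserving embedding $\iota_k:V\to U$ that takes $S_a$ to $L_a$. We thicken $L$ and the end segments in the same way for all $k$. The framings of the arcs outside $B$ may be chosen arbitrarily.

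Let $\beta_k\in\Diff_\partial(U)$ be the extension of $\beta$ via $\iota_k$. Since $L_1$ bounds a $3$--ball, Theorem \ref{thm_BG} (2) shows that $\beta_k\in\Diff_{PI}(U)$.

\begin{Lemma}\label{lem_simply_connected}
Suppose $U$ is embedded in the interior of a compact simply connected $4$--manifold $X$. Then the framings can be chosen so that every $\beta_k$ is isotopic to $\beta_0$ in $\Diff_\partial(X)$.
\end{Lemma}

\begin{proof}
The complement of the interior of $B$ in $X$ is simply connected. So the arcs used for $\iota_k$ are homotopic there, relative to their endpoints, to the arcs used for $\iota_0$. In dimension $4$, they are then isotopic. Transport the framings along this isotopy. The embeddings $\iota_k$ and $\iota_0$ are then isotopic in $X$.
\end{proof}

\section{The values of $\Theta_l$}

Let $M$, $\phi$, $U$ be as in Theorem \ref{thm_C}. This section proves the following formula.

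\begin{Proposition}\label{prop_values}
For all $k\geq0$ and $l\geq l_0$ we have $\beta_k\in G_l$. Moreover,
\[
\Theta_l(\beta_l)=\pm\lambda_0^2\lambda_m\neq0,\qquad\text{and}\qquad\Theta_l(\beta_k)=0\ \text{ if }|k-l|>m.
\]
\end{Proposition}

Fix $k$ and $l$. Since $\phi$ vanishes on $L_3$, the embedding $\iota_k$ lifts to $\tM$. Identify $V$ with one lift, and write $V_j=t^jV$. These sets are disjoint. By the choice of the arcs, there is a lift $\widetilde B$ of $B$ such that
\begin{equation}\label{eq_heights}
S_a\subset t^{h_a}\widetilde B,\qquad(h_1,h_2,h_3)=(0,k,3k).
\end{equation}
We call the translates of $S_1,S_2,S_3$ \emph{core spheres}. Each translate of $\widetilde B$ contains exactly three core spheres, and they form a copy of $L$. A core sphere $S$ bounds a compact chain $R(S)$ in the translate of $\widetilde B$ that contains it. If $S$ and $S'$ are core spheres of dimensions $1$ and $2$, in either order, then
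\begin{equation}\label{eq_unlinked}
R(S)\cdot S'=0.
\end{equation}
We write $[x,y]$ for points of $W$, and we use differential forms throughout.

\subsection{Integration over core spheres}

\begin{Lemma}\label{lem_slice}
Let $S$ be a core sphere. Integrating $\omega_i$ over $y\in S$ gives the class in $\cH^*(\tM,\bigcup_st^{-r_i-s}S)$ that is dual to
\[
\pm\sum_s\lambda_s\,R(t^{-r_i-s}S).
\]
Integrating over $x\in S$ gives the same formula with $t^{r_i+s}$ in place of $t^{-r_i-s}$.
\end{Lemma}

\begin{proof}
The class $\omega_i$ is dual to the compact chain $\Pi_i=T^{r_i}\Pi$. After a perturbation, intersect $\Pi_i$ with $\tM\times R(S)$ and project to the first factor. By \eqref{eq_boundary}, the boundary of the resulting compact chain has two parts. One is $\pm\sum_s\lambda_st^{-r_i-s}R(S)$. The other is the projection of $\Pi_i\cap(\tM\times S)$, which is dual to the integral of $\omega_i$ over $y\in S$. This proves the first statement, and the second is symmetric.
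\end{proof}

Suppose $S,S',S''$ are distinct core spheres. By \eqref{eq_unlinked}, the class in $\cH^*(\tM,S)$ dual to $R(S)$ is represented by a closed form $\delta_S$ that vanishes near $S'\cup S''$. Define $\delta_{S'}$ and $\delta_{S''}$ in the same way. When the degrees add up to $4$, let
\[
\bar\mu(S,S',S'')=\int_{\tM}\delta_S\,\delta_{S'}\,\delta_{S''}.
\]
This is Milnor's triple linking number. It does not depend on the choices, by Lemma \ref{lem_absolute}.

\begin{Lemma}\label{lem_milnor}
We have $\bar\mu(S,S',S'')=\pm1$ if the three spheres lie in the same translate of $\widetilde B$, and $\bar\mu(S,S',S'')=0$ otherwise.
\end{Lemma}

\begin{proof}
Each form can be chosen with support in the translate of $\widetilde B$ that contains its sphere. This gives the second statement. In the first case the spheres form a copy of $L$, and the integral equals $\pm\int_\Sigma\delta_{L_1}\delta_{L_2}$. The two closed $1$--forms vanish near $\partial\Sigma$, and their periods on the standard curves of $\Sigma$ are $(\pm1,0)$ and $(0,\pm1)$. So the integral is $\pm1$.
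\end{proof}

\subsection{Thickening the diagonals}
Let $\tilde\beta$ be the lift of $\beta_k$ that is supported in $\bigcup_jV_j$. The induced diffeomorphism of $W$ factors as
\[
F=F_1F_2,\qquad F_1=\tilde\beta\times\id,\qquad F_2=\id\times\tilde\beta.
\]
The two factors do not preserve the diagonals, but they do preserve the disjoint compact sets
\[
\Delta_r^+=\Delta_r\cup(V_0\times V_r)\subset W.
\]
Let $P_i^+=\bigcup_{s=0}^m\Delta^+_{r_i+s}$. We call $P_1^+,P_2^+,P_3^+$ the \emph{thick poles}. By excision, the homology of $(\Delta_r^+,\Delta_r)$ is that of $(V\times V,\Delta_V)$, where $\Delta_V$ is the diagonal of $V$.

\begin{Lemma}\label{lem_representative}
The class $\omega_i\in\cH_i^3(W)$ is represented by a closed form that vanishes near $P_j^+$ for both $j\neq i$.
\end{Lemma}

\begin{proof}
Take any representative, and let $\Delta_r$ be a component of $P_j$ with $j\neq i$. The form vanishes near $\Delta_r$, so it defines a class in $H^3(\Delta_r^+,\Delta_r)\cong H^3(V\times V,\Delta_V)$. This group injects into $H^3(V\times V)$, because $H^2(V\times V)\to H^2(\Delta_V)$ is onto. The group $H_3(V_0\times V_r)$ is spanned by products of core spheres of dimensions $1$ and $2$. The integrals of the form over these products are zero, by Lemma \ref{lem_slice} and \eqref{eq_unlinked}. Hence, near $\Delta_r^+$, the form has a primitive that vanishes near $\Delta_r$. Cut off this primitive and subtract its differential. Do this for each $r$.
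\end{proof}

From now on, $\omega_i$ denotes such a form. Let $Z$ be the mapping torus of $F$, and let $\hat P_i\subset\hat P_i^+\subset Z$ be the mapping tori of $P_i\subset P_i^+$. The next lemma allows us to compute with the thick poles.

\begin{Lemma}\label{lem_thick}
For $i=1,2,3$, suppose $u_i^+$ is a closed $3$--form on $Z\setminus\hat P_i^+$ that has type $i$ with respect to the thick poles and restricts to $\omega_i$ on a fiber. Then $\beta_k\in G_l$, and $\Theta_l(\beta_k)=\int_Zu_1^+u_2^+u_3^+$.
\end{Lemma}

\begin{proof}
Let $\mathcal G_i^*$ denote the groups $\cH_i^*$ for the triple of poles in which only the $i$th pole is thickened. Removing the closed set $P_i^+\setminus P_i$ gives, by duality, exact sequences
\begin{align*}
H_5(P_i^+,P_i)\to\ &\cH_i^3(W)\to\mathcal G_i^3(W)\to H_4(P_i^+,P_i),\\
&\cH_i^3(Z)\to\mathcal G_i^3(Z)\to H_5(\hat P_i^+,\hat P_i).
\end{align*}
Restriction to a fiber maps the second row to the first. Since $V$ is homotopy equivalent to a $2$--complex, $H_5(P_i^+,P_i)=0$. So $\cH_i^3(W)\to\mathcal G_i^3(W)$ is injective, and by the Wang sequence so is $H_5(\hat P_i^+,\hat P_i)\to H_4(P_i^+,P_i)$.

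The restriction of $[u_i^+]\in\mathcal G_i^3(Z)$ to the fiber comes from $\omega_i\in\cH_i^3(W)$. By the second injectivity statement, $[u_i^+]$ comes from a class $[u_i]\in\cH_i^3(Z)$. By the first, $[u_i]$ restricts to $\omega_i$. Hence $\beta_k\in G_l$.

Choose disjoint neighborhoods $N_i$ of $\hat P_i^+$ such that $u_j^+$ vanishes on $N_i$ for $j\neq i$. On $Z\setminus\hat P_i^+$, write $u_i=u_i^++d\xi_i$, where $\xi_i$ has the supports prescribed for $\mathcal G_i$. Subtract $d(\varrho_i\xi_i)$ from $u_i$, where the function $\varrho_i$ is $0$ near $\hat P_i^+$ and $1$ outside $N_i$. After this change, $u_i=u_i^+$ outside $N_i$. The forms $u_1u_2u_3$ and $u_1^+u_2^+u_3^+$ then both vanish on each $N_i$, and they agree elsewhere.
\end{proof}

\subsection{The contributions of $F_1$ and $F_2$}
The map $F_2$ is supported in the closed region $\tM\times V\subset W$, where it equals $\id\times\beta$. The thick pole $P_i^+$ meets this region in $Q_i\times V$, where
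\[
Q_i=\bigcup_{s=0}^mV_{-r_i-s}.
\]
By the K\"unneth theorem, on this region we can write
\begin{equation}\label{eq_kunneth}
\omega_i=\sum_{a=0}^3\delta_{i,a}\,\eta_a+d\zeta_i.
\end{equation}
Here the $\delta_{i,a}$ are closed forms of type $i$ on $\tM$ with respect to the poles $Q_1,Q_2,Q_3$, and $\zeta_i$ is a form of type $i$ on $\tM\times V$. Define
\[
\alpha_i=\sum_a(-1)^{\deg\delta_{i,a}}\,\delta_{i,a}\,\mu_a+F_2^*\zeta_i-\zeta_i.
\]
This form vanishes near $\tM\times\partial V$. It therefore extends by zero to a form on $W\setminus P_i^+$ of type $i$ with respect to the thick poles. By Lemma \ref{lem_mu}, $d\alpha_i=F_2^*\omega_i-\omega_i$. So
\[
\omega_i^{(2)}=\omega_i+d(\chi\alpha_i)
\]
is a closed form on $I\times(W\setminus P_i^+)$ that equals $\omega_i$ near one end and $F_2^*\omega_i$ near the other. The same construction on $V\times\tM$ gives a form $\omega_i^{(1)}$ that goes from $\omega_i$ to $F_1^*\omega_i$. For $e=1,2$, let
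\[
J_e=\int_{I\times W}\omega_1^{(e)}\omega_2^{(e)}\omega_3^{(e)}.
\]

\begin{Lemma}\label{lem_contributions}
For $\mathbf s=(s_1,s_2,s_3)\in\{0,\dots,m\}^3$, let
\[
\gamma_1(\mathbf s)=(r_2+s_2)-(r_1+s_1),\qquad\gamma_2(\mathbf s)=(r_3+s_3)-(r_2+s_2).
\]
Then
\[
J_2=\sum_{(\gamma_1,\gamma_2)=(k,2k)}\pm\lambda_{s_1}\lambda_{s_2}\lambda_{s_3},\qquad J_1=\sum_{(\gamma_1,\gamma_2)=(2k,k)}\pm\lambda_{s_1}\lambda_{s_2}\lambda_{s_3}.
\]
\end{Lemma}

\begin{proof}
Consider $J_2$. Outside $I\times\tM\times V$, the integrand is a $9$--form pulled back from the $8$--manifold $W$, so it is zero. On $I\times\tM\times V$, we have
\[
\omega_i^{(2)}=\sum_a\delta_{i,a}\,\tilde\eta_a+d\tilde\zeta_i,\qquad\tilde\zeta_i=\zeta_i+\chi\,(F_2^*\zeta_i-\zeta_i).
\]
We use Stokes' theorem to drop the terms $d\tilde\zeta_i$ one at a time. The $8$--forms that appear are products of forms of the three different types, so they have compact support away from the poles. On $I\times\tM\times\partial V$ they are pulled back from a $7$--manifold, and so they vanish. Their restrictions to $\{1\}\times\tM\times V$ are the pull-backs by $F_2$ of their restrictions to $\{0\}\times\tM\times V$, so these two boundary terms cancel. Hence
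\begin{equation}\label{eq_product_formula}
J_2=\sum_{a,b,c}\pm\Big(\int_{\tM}\delta_{1,a}\,\delta_{2,b}\,\delta_{3,c}\Big)\Big(\int_{I\times V}\tilde\eta_a\tilde\eta_b\tilde\eta_c\Big).
\end{equation}
The second factor vanishes unless the degrees of $\eta_a,\eta_b,\eta_c$ add up to $5$. So we may assume $a,b,c\neq0$.

For $a\neq 0$, integrating \eqref{eq_kunneth} over $y\in S_a$ and applying Lemma \ref{lem_slice} shows that the class of $\delta_{i,a}$ in $\cH^*(\tM,Q_i)$ is dual to $\pm\sum_s\lambda_sR(t^{-r_i-s}S_a)$. By \eqref{eq_unlinked}, each summand is dual to a form that vanishes near the other two poles $Q_j$. Lemma \ref{lem_absolute} now shows that the first factor in \eqref{eq_product_formula} equals
\[
\pm\sum_{\mathbf s}\lambda_{s_1}\lambda_{s_2}\lambda_{s_3}\ \bar\mu\big(t^{-r_1-s_1}S_a,\ t^{-r_2-s_2}S_b,\ t^{-r_3-s_3}S_c\big).
\]
By \eqref{eq_heights} and Lemma \ref{lem_milnor}, the number $\bar\mu$ is $\pm1$ if
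\[
h_a-r_1-s_1=h_b-r_2-s_2=h_c-r_3-s_3,
\]
and is zero otherwise. The numbers $r_i+s_i$ increase strictly with $i$. So this condition holds exactly when $(a,b,c)=(1,2,3)$ and $(\gamma_1,\gamma_2)=(k,2k)$. The formula for $J_2$ follows from Lemma \ref{lem_cubic}.

For $J_1$, we use the second statement of Lemma \ref{lem_slice}. The condition becomes
\[
h_a+r_1+s_1=h_b+r_2+s_2=h_c+r_3+s_3,
\]
which holds exactly when $(a,b,c)=(3,2,1)$ and $(\gamma_1,\gamma_2)=(2k,k)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_values}]
Follow $\omega_i^{(2)}$ by $F_2^*\omega_i^{(1)}$ along the interval. The resulting form goes from $\omega_i$ to $F_2^*F_1^*\omega_i=F^*\omega_i$, so it descends to a form $u_i^+$ on $Z\setminus\hat P_i^+$. Since $F_2$ preserves the orientation, Lemma \ref{lem_thick} gives $\beta_k\in G_l$ and
\[
\Theta_l(\beta_k)=J_1+J_2.
\]
By \eqref{eq_labels},
\[
\gamma_1=l+s_2-s_1,\qquad\gamma_2=2l-m+s_3-s_2.
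\]
As $l>3m$, we always have $\gamma_1\leq l+m<2l-2m\leq\gamma_2$. So the sum for $J_1$ is empty. If $|k-l|>m$, then $\gamma_1\neq k$, and the sum for $J_2$ is empty too. If $k=l$, then $(\gamma_1,\gamma_2)=(k,2k)$ means that $s_1=s_2$ and $s_3=s_2+m$. The only solution is $\mathbf s=(0,0,m)$, so $J_2=\pm\lambda_0^2\lambda_m$.
\end{proof}

\section{Proof of Theorem \ref{thm_C}}

For $i\geq1$, let
\[
k_i=l_0+i(m+1),\qquad f_i=\beta_{k_i}\circ\beta_0^{-1}\in\Diff_{PI}(U).
\]
By Lemma \ref{lem_simply_connected}, the $f_i$ can be chosen to be isotopic to the identity in $\Diff_\partial(X)$. By Propositions \ref{prop_hom} and \ref{prop_values}, every $f_i$ lies in every $G_{k_j}$, and
\begin{equation}\label{eq_diagonal}
\Theta_{k_j}(f_i)\neq0\quad\text{if and only if}\quad i=j.
\end{equation}
So the $f_i$ are linearly independent in $\pi_0\Homeo(M,\phi)$.

By Proposition \ref{prop_vanishing}, each element of $\Homeo(M,\phi)$ lies in the subgroup $\ker\Theta_l$ for all sufficiently large $l$. A finitely generated subgroup of $\pi_0\Homeo(M,\phi)$ is therefore contained in $\ker\Theta_l$ for all sufficiently large $l$. By \eqref{eq_diagonal}, it contains only finitely many $f_i$. This proves Statement (1).

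Given $Y$ and $w$, choose $N$ such that $k_N\geq l(Y,w)$. If $g$ is isotopic to a nontrivial element of $A_N$, then \eqref{eq_diagonal} gives $\Theta_{k_j}(g)\neq0$ for some $j\geq N$. Corollary \ref{cor_vanishing} then implies $d(Y,gY)>w$. This proves Statement (2).

If $b_2(M)=0$, then by Proposition \ref{prop_hom} each $\Theta_{k_j}$ is a homomorphism from the whole group $\pi_0\Homeo(M,\phi)$ to $\bR$. Statement (3) follows from \eqref{eq_diagonal}. \qed

\begin{remark}
The exterior of an oriented surface of genus $g$ in $S^4$ has Euler characteristic $2g$. When $g>0$, its infinite cyclic cover therefore has infinite-dimensional homology, and our argument does not apply. We do not know whether Theorems \ref{thm_A} and \ref{thm_B} hold for all knotted surfaces of positive genus.
\end{remark}

\end{document}
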